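\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}
\newtheorem{hypo}{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\ho}{\mathrm{hom}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\calP}{\mathcal P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dbar}{\,{\mathchar'26\mkern-12mu d}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Regularized correctors with negative mass]
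{Regularized correctors with negative mass: Rayleigh damping and
radiative transfer in stochastic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}\small
\noindent{\bf Abstract.}
In random media, regularization by a zero-order term $T^{-1}$ followed by
extrapolation improves the approximation of homogenized coefficients only down
to the order $T^{-d/2}$. We study this obstruction when the zero-order term is
negative, that is, for waves. The coefficients are local functions of a Poisson
process in dimension $d\ge2$, with arbitrary ellipticity contrast. We prove that
the spectral measure of a plane wave with small wave vector $\xi$ is
asymptotically Lorentzian, with an explicit width homogeneous of degree $d+1$
in $\xi$. This is Rayleigh's law. Consequently the wave equation homogenizes for
all times $t\ll\e^{-d}$, where corrector expansions reach about $\e^{-d/2}$, and
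for Poisson inclusions it does not homogenize at times $t\sim\e^{-d}$. On this
last time scale we derive the radiative transfer equation.

\medskip
\noindent{\bf Keywords:} stochastic homogenization, regularized corrector,
spectral measure, wave equation, Rayleigh scattering, radiative transfer.
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

\noindent Homogenization describes the low frequencies of a heterogeneous
elliptic operator by means of constant coefficients. Any use of the theory,
numerical or analytical, raises the question of how accurate this description
can be made. A convenient place to ask it is the regularized corrector equation
\begin{equation}\label{eq:massive}
T^{-1}\phi_T-\nabla\cdot A(\xi+\nabla\phi_T)=0\qquad\text{in }\R^d .
\end{equation}
Gloria and Habibi \cite{GH} showed that Richardson extrapolation in $T$ yields the
homogenized coefficients to any order in $T^{-1}$ if $A$ is periodic or in the
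Kozlov class. For Poisson inclusions in dimensions $d<6$ their bounds stop at
$T^{-d/2}$, an order they regard as optimal. They trace this to the bottom of the
spectrum of $-\nabla\cdot A\nabla$.

\medskip
\noindent A positive mass $T^{-1}$ only sees that spectrum from a distance. Here
we ask how far homogenization remains valid inside it, where $T^{-1}=-\omega^2$.
The model problem is
\begin{equation}\label{eq:wave}
\partial_t^2u_\e+L_\e u_\e=0,\qquad u_\e(0)=f,\quad\partial_tu_\e(0)=0,
\qquad L_\e:=-\nabla\cdot A(\tfrac\cdot\e)\nabla .
\end{equation}
Errors in the effective coefficients accumulate with time, so the question
becomes: up to which time is $u_\e$ close to a deterministic wave? For periodic
coefficients, correctors of higher order give access to any power of $\e^{-1}$.
For random coefficients only about $d/2$ correctors are stationary, and the
estimates of Benoit and Gloria \cite{BG} and of Duerinckx, Gloria and Ruf
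\cite{DGR} cover times up to about $\e^{-d/2}$. For a class of one-dimensional
media, Sch\"affner and Schweizer \cite{SS} found the critical time $\e^{-1}$.

\medskip
\noindent The physical prediction is $\e^{-d}$ in every dimension. Formally, a
term $T^{-d/2}$ (times a logarithm if $d$ is even) continued to
$T^{-1}=-\omega^2$ has an imaginary part of order $\omega^d$. Waves of frequency
$\omega$ should then be damped at a rate $\omega^{d+1}$, as found by Rayleigh
\cite{Ray} for $d=3$, and their energy should obey a radiative transfer equation
\cite{RPK}. We prove these predictions, with no restriction on the contrast.
\begin{enumerate}
\item The spectral measure of the plane wave $e^{i\xi\cdot x}$ is asymptotically
Lorentzian as $\xi\to0$. Its half-width $\gamma(\xi)$ is homogeneous of degree
$d+1$ and is given by a formula in terms of correctors
(Theorem~\ref{th:line}).
\item For $t\ll\e^{-d}$ the solution of \eqref{eq:wave} is close to a
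deterministic dispersive wave. Uniformly for $t\lesssim\e^{-d}$,
\[
\E\|u_\e(t)-\E u_\e(t)\|_{L^2}^2=\frac12\int
\big(1-e^{-2t\e^d\gamma(\xi)}\big)|\hat f(\xi)|^2\frac{d\xi}{(2\pi)^d}+o(1)
\]
(Corollary~\ref{co:horizon}). For Poisson inclusions $\gamma>0$, so that
$\e^{-d}$ is the exact time horizon of homogenization.
\item At times of order $\e^{-d}$ the phase-space density of the wave converges
in probability to the solution of a radiative transfer equation
(Theorem~\ref{th:rt}).
\end{enumerate}
The limits are obtained without a rate, the one in (3) is weak in time, and we
claim nothing for $t\gg\e^{-d}$.

\medskip
\noindent Kinetic limits are known for weak disorder: see Spohn \cite{Sp} and
Erd\H os and Yau \cite{EY} for the Schr\"odinger equation, and Lukkarinen and
Spohn \cite{LS} and Butz \cite{Bu} for classical waves. In \eqref{eq:wave} the
disorder is not weak, and we know of no earlier result at times $\e^{-d}$ for
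$d\ge2$. Our method is to let homogenization produce the small parameter. We
modify \eqref{eq:massive} by a frequency cut-off, which keeps it well posed for
negative mass. This is an instance of the smooth Feshbach map \cite{BCFS}. It
reduces $L_\e$ exactly to a lattice operator whose random part is a regularized
version of the homogenization commutator of \cite{DGO} and has size $\e^{d/2}$.
For this operator we follow the scheme introduced by Black, Drogin and
Hern\'andez \cite{BDH} for the Gaussian Anderson model: $\ell^p$ bounds just above
the kinetic scale, then concentration, then a self-consistent equation. Our
potential is correlated, non-Gaussian and non-diagonal, so we give complete proofs.

\medskip
\noindent Section~\ref{sec:results} contains the setting and the main results.
The reduction to a lattice operator is done in Section~\ref{sec:reg}, and its
resolvent is studied in Section~\ref{sec:kin}. In Section~\ref{sec:proofs} we
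return to the wave equation.

\medskip
\noindent Our notation is as follows:
\begin{itemize}
\item $\br x:=1+|x|$, $\nabla^*:=-\nabla\cdot$, $D:=-i\nabla$,
$\dbar\xi:=(2\pi)^{-d}d\xi$, and $B_r(x)$ is a ball;
\item $\hat f(\xi):=\int e^{-ix\cdot\xi}f$ on $\R^d$, with a sum on $\Z^d$, where
$\xi\in[-\pi,\pi]^d$; translation-invariant operators are identified with their
symbols;
\item $(\cdot,\cdot)$ is the scalar product of $L^2$ or $\ell^2$, and $\|\cdot\|_p$
is the norm of $L^p(\Omega)$;
\item constants in $\lesssim$ are independent of $\e$ and of points in space, but
may depend on the exponents $p,N<\infty$, which are arbitrary;
\item $X\lessapprox Y$ means that $X\lesssim\e^{-\iota}Y$ for every $\iota>0$.
\end{itemize}

\section{Correctors, scattering kernel, and spectral measures}\label{sec:results}

\subsection{Stochastic homogenization}

The following hypothesis is in force throughout.

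\begin{hypo}
Let $d\ge2$ and let $\calP$ be a stationary Poisson point process on $\R^d$,
possibly with i.i.d.\ marks. We assume that
$A(x)=\mathcal A((\calP-x)|_{B_{r_0}})$ for some $r_0>0$ and some measurable map
$\mathcal A$ with values in the symmetric matrices between $\alpha\,\mathrm{Id}$
and $\beta\,\mathrm{Id}$, where $0<\alpha\le\beta<\infty$.
\end{hypo}

\noindent The main example is that of \emph{Poisson inclusions}:
$A=\alpha\,\mathrm{Id}$ on the union of the balls of a fixed radius centered at
$\calP$, and $A=\beta\,\mathrm{Id}$ elsewhere, with $\alpha<\beta$.

Let $\phi_i$ be the correctors, $\Phi$ the matrix with columns $e_i+\nabla\phi_i$,
and $A_\ho=\E[A\Phi]$. Let $\sigma_i$ be the skew-symmetric flux correctors,
$\nabla\cdot\sigma_i=A\Phi e_i-A_\ho e_i$. We use two known results, valid for
any finite range of dependence. First, for a suitable choice of additive constants
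(\cite[Corollary~2]{GO}, see also \cite{AKM}),
\begin{equation}\label{eq:cor}
\Big\|\int_{B_1(x)}|\phi|^2+|\sigma|^2\Big\|_p\lesssim\log(2+|x|).
\end{equation}
Second, there is a stationary field $\mathcal C\ge1$ with finite moments of all
orders such that, if $\nabla\cdot A\nabla u=0$ in $B_R(x)$ and $1\le r\le R$,
\begin{equation}\label{eq:lip}
\fint_{B_r(x)}|\nabla u|^2\le\mathcal C(x)\fint_{B_R(x)}|\nabla u|^2 .
\end{equation}
This is the large-scale Lipschitz estimate \cite{AS,AKM,GNO}. Letting
$R\uparrow\infty$ shows that $\fint_{B_r}|\Phi|^2$ has finite moments of all orders.

\subsection{The scattering kernel}

For $j\in\Z^d$ let $\calP_j$ be the restriction of $\calP$ to $j+[0,1)^d$, and let
$\mathcal F_j$ be generated by the $\calP_i$ with $i\le j$ in lexicographic order.
A superscript $j$ means that $\calP_j$ is replaced by an independent copy. Thus
$A^j=A$ outside $B_{r_1}(j)$, where $r_1:=r_0+\sqrt d$.

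\begin{defi}
Set $\omega(\xi):=(\xi\cdot A_\ho\xi)^{1/2}$ and
\[
Y_j:=\int_{\R^d}\Phi^{\mathsf T}(A-A^j)\Phi^j,\qquad Y:=\E[Y_0|\mathcal F_0],
\qquad q(\xi,\xi'):=\E[(\xi\cdot Y\xi')^2].
\]
The scattering kernel and the damping rate are
\[
S(\xi,d\xi'):=\frac{\pi\,q(\xi,\xi')}{2\,\omega(\xi)^2}\,
\delta\big(\omega(\xi')-\omega(\xi)\big)\dbar\xi',
\qquad\gamma(\xi):=\tfrac12S(\xi,\R^d).
\]
\end{defi}

\noindent The rate $\gamma$ is homogeneous of degree $d+1$. A martingale formula of
the same type as $q$ gives the variance of the effective conductance in \cite{BSW}.

\begin{prop}\label{pr:pos}
The matrix $Y$ is symmetric. For Poisson inclusions, $\gamma(\xi)>0$ for all
$\xi\ne0$.
\end{prop}

\begin{proof}
Let $\nabla w_\xi\in L^2$ solve
$-\nabla\cdot A^0\nabla w_\xi=\nabla\cdot(A^0-A)\Phi\xi$. Then
$\Phi^0\xi-\Phi\xi-\nabla w_\xi$ is the gradient of a sublinear $A^0$-harmonic
function. It vanishes by Caccioppoli's inequality and \eqref{eq:lip}. Hence
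\begin{equation}\label{eq:Y}
\xi'\cdot Y_0\xi=\int\Phi\xi'\cdot(A-A^0)\Phi\xi
+\int\nabla w_{\xi'}\cdot A^0\nabla w_\xi ,
\end{equation}
which proves the symmetry.

By Theorem~\ref{th:line} below, whose proof does not use positivity, $\gamma$ is
determined by the law of $A$ and its positivity is invariant under dilations.
We may thus assume that the inclusions have radius $\sqrt d$. Then any point of
$\calP_0$ forces $A=\alpha\,\mathrm{Id}$ on all of $[0,1)^d$. On the event
$\{\calP_0=\emptyset\}$ we have $A\ge A^0$, so that \eqref{eq:Y} gives
\[
\E\big[\xi\cdot Y\xi\;1_{\calP_0=\emptyset}\big]\ge(\beta-\alpha)\,
\mathbb P(\calP_0\ne\emptyset)\,\E\big[1_{A=\beta\mathrm{Id}}|\Phi\xi|^2\big].
\]
If the last expectation were zero, then $A\Phi\xi=\alpha\Phi\xi$ and
$A_\ho\xi=\alpha\xi$. This contradicts $A_\ho\ge\E[A^{-1}]^{-1}>\alpha$. Hence
$q(\xi,\xi)>0$, and $\gamma(\xi)>0$ by continuity of $q$.
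\end{proof}

\subsection{Spectral measures and waves}

Let $\mathcal L_\xi=-(\nabla+i\xi)\cdot A(\nabla+i\xi)$ act on square-integrable
stationary fields, and let $\mu_\xi$ be the spectral measure of
$\mathcal L_\xi^{1/2}$ associated with the constant field $1$. By stationarity,
for bounded Borel $F$,
\begin{equation}\label{eq:fiber}
\E[F(\sqrt{L_\e})]\quad\text{is the Fourier multiplier}\quad
\xi\mapsto\int F(\nu/\e)\,\mu_{\e\xi}(d\nu).
\end{equation}
For resolvents this symbol is continuous. Let $\omega_\eff(\xi)$ be the smallest
median of the probability measure $\mu_\xi$. Set $\ell(r):=1$ if $d$ is odd and
$\ell(r):=1+|\log r|$ if $d$ is even.

\begin{theo}\label{th:line}
For every $\tau>0$,
\begin{equation}\label{eq:line}
\lim_{\xi\to0}\ \sup_{0\le t\le\tau|\xi|^{-d-1}}
\Big|\int e^{-it\nu}\mu_\xi(d\nu)-e^{-it\omega_\eff(\xi)-t\gamma(\xi)}\Big|=0 .
\end{equation}
Moreover, there is an even polynomial $P(\xi)=\xi\cdot A_\ho\xi+O(|\xi|^4)$ of
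degree at most $d+1$ such that, as $\xi\to0$,
\begin{equation}\label{eq:disp}
\omega_\eff(\xi)^2=P(\xi)+O\big(|\xi|^{d+2}\ell(|\xi|)\big).
\end{equation}
\end{theo}

\begin{corollary}\label{co:horizon}
Let $f\in L^2(\R^d)$, let $u_\e$ solve \eqref{eq:wave}, and set
$\omega_\e(\xi):=\e^{-1}\omega_\eff(\e\xi)$. For every $\tau>0$, uniformly for
$0\le t\le\tau\e^{-d}$,
\begin{gather}
\big\|\E u_\e(t)-e^{-t\e^d\gamma(D)}\cos(t\omega_\e(D))f\big\|_{L^2}=o(1),
\label{eq:mean}\\
\E\|u_\e(t)-\E u_\e(t)\|_{L^2}^2=\frac12\int(1-e^{-2t\e^d\gamma})|\hat f|^2\dbar\xi+o(1).
\label{eq:var}
\end{gather}
In particular:
\begin{itemize}
\item If $\e^dt_\e\to0$, then
$\sup_{t\le t_\e}\E\|u_\e(t)-\cos(t\omega_\e(D))f\|_{L^2}^2\to0$. If
$\e^d\ell(\e)t_\e\to0$, one may replace $\omega_\e(\xi)$ by
$\e^{-1}|P(\e\xi)|^{1/2}$.
\item For Poisson inclusions, $f\ne0$ and $\tau>0$, the distance in
$L^2(\Omega\times\R^d)$ from $u_\e(\tau\e^{-d})$ to the deterministic functions has
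a positive limit.
\end{itemize}
\end{corollary}

\begin{rem}
For Poisson inclusions in dimension $3$, an effective equation of order four is
thus valid exactly for $t\ll\e^{-3}$. In dimension $2$, the usual homogenized
equation is valid for $t\ll\e^{-2}|\log\e|^{-1}$.
\end{rem}

\noindent We turn to the scattered part of the wave. For $\|f\|_{L^2}=1$ set
$\psi_\e(\tau):=\exp(-i\tau\e^{-d}\sqrt{L_\e})f$, so that
$u_\e(\tau\e^{-d})=\re\psi_\e(\tau)$ for real $f$. Let $W(\tau)$ be the probability
measure on $\R^d\times\R^d$ that solves the radiative transfer equation
\[
\partial_\tau W+\nabla\omega(\xi)\cdot\nabla_xW
=\int\big(W(x,\xi')-W(x,\xi)\big)S(\xi,d\xi'),
\qquad W(0)=\delta_0\otimes|\hat f|^2\dbar\xi .
\]
By this we mean the law at time $\tau$ of a particle that moves with velocity
$\nabla\omega(\xi)$ and whose wave vector jumps with rates $S$.

\begin{theo}\label{th:rt}
For every Schwartz function $\mathbf a(x,\xi)$ and every $\varphi\in L^1(\R_+)$,
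\[
\lim_{\e\downarrow0}\E\Big|\int_0^\infty\varphi(\tau)
\Big(\big(\psi_\e(\tau),\mathbf a(\e^dx,D)\psi_\e(\tau)\big)
-\int\mathbf a\,dW(\tau)\Big)d\tau\Big|=0 .
\]
\end{theo}

\section{Regularization with a complex mass}\label{sec:reg}

\subsection{Reduction to a lattice operator}

Set $A_\e:=A(\frac\cdot\e)$, $b:=A_\e-A_\ho$ and $h_0:=\omega^2$. Fix an even
$\chi\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$. For complex $|z|\le\alpha/4$
define
\[
g_z:=\frac{1-\chi^2}{h_0-z},\qquad\Pi_z:=\nabla g_z(D)\nabla^*,\qquad
\Xi_z:=b(1+\Pi_zb)^{-1}.
\]
Without the cut-off, and for $\e=1$ and $z=-T^{-1}$, the operator
$(1+\Pi_zb)^{-1}$ would map $\xi$ to the field $\xi+\nabla\phi_T$ of
\eqref{eq:massive}. The cut-off removes the wave vectors at which a negative mass
destroys coercivity.

For a real Schwartz function $\kappa$ we write $\kappa_x:=\kappa(\cdot-x)$ and
\[
v_z(x,y):=\int\nabla\kappa_x\cdot\Xi_z\nabla\kappa_y .
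\]
This kernel is symmetric in $(x,y)$, holomorphic in $z$, and real for real $z$.
Unless otherwise stated, $\hat\kappa=\chi$ and $v_z$ is viewed as a matrix on
$\ell^2(\Z^d)$. Then $v_z=J^*\nabla^*\Xi_z\nabla J$, where
$J:\ell^2(\Z^d)\to L^2(\R^d)$ is given by $J\delta_x=\kappa_x$. Note that
$\widehat{Jf}=\chi\hat f$ and $JJ^*=\chi^2(D)$. Fix a smooth
$2\pi\Z^d$-periodic function $h_*$ with $h_*=h_0$ on $B_2$ and $h_*\ge\alpha$ on
$[-\pi,\pi]^d\setminus B_1$.

\begin{lemma}\label{le:fesh}
There is $0<E_*\le\alpha/16$ such that the following holds for $|z|\le4E_*$ and
every symmetric field $\alpha\le A_\e\le\beta$. The operator $1+\Pi_zb$ is
invertible, and its inverse is bounded on $L^2(\br{x-y}^Ndx)$ uniformly in
$A_\e,z,y$. If $\im z>0$, then
\[
G^\eff:=(h_*(D)+v_z-z)^{-1}
\]
exists and has norm at most $1/\im z$. For $f\in\ell^2$, the Fourier transforms of
$(L_\e-z)^{-1}Jf$ and $G^\eff f$ agree on $B_1$.
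\end{lemma}

\begin{proof}
\step1 Invertibility.

\noindent Write $\Pi_0=\Gamma\Gamma^*$ with $\Gamma:=\nabla g_0(D)^{1/2}$. Since
$\Gamma^*A_\ho\Gamma=1-\chi^2$, we have
$1+\Gamma^*b\Gamma=\chi^2+\Gamma^*A_\e\Gamma\ge\alpha/\beta$. Hence
$(1+\Pi_0b)^{-1}=1-\Gamma(1+\Gamma^*b\Gamma)^{-1}\Gamma^*b$ is bounded. As
$\|\Pi_z-\Pi_0\|\lesssim|z|$, so is $(1+\Pi_zb)^{-1}$ for small $|z|$. Conjugation by
$e^{i\theta\cdot x}$ fixes $b$ and translates the symbol of $\Pi_z$, all of whose
derivatives are bounded. Differentiating in $\theta$ shows that all iterated
commutators of $(1+\Pi_zb)^{-1}$ with $x$ are bounded. The weighted estimate follows.

\step2 Reduction.

\noindent The resolvent identity gives $\im\Xi_z=-\Xi_z^*(\im\Pi_z)\Xi_z\le0$ for
$\im z>0$, whence the bound on $G^\eff$. For $\varphi\in H^2$, the function
$U:=\varphi-g_z(D)\nabla^*\Xi_z\nabla\varphi$ satisfies
\begin{equation}\label{eq:U}
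\nabla U=(1+\Pi_zb)^{-1}\nabla\varphi,\qquad
(L_\e-z)U=(h_0(D)-z)\varphi+\chi^2(D)\nabla^*\Xi_z\nabla\varphi ,
\end{equation}
because $L_\e=h_0(D)+\nabla^*b\nabla$ and $b\nabla U=\Xi_z\nabla\varphi$. For
$\varphi=JG^\eff f$ the last right-hand side equals
$J(h_*(D)-z+v_z)G^\eff f=Jf$. It remains to note that $g_z=0$ and $\chi=1$ on $B_1$.
\end{proof}

\subsection{Fluctuations of the effective potential}

\begin{prop}\label{pr:v}
Let $\kappa$ be any real Schwartz function. For $0<\e\le1$, $|z|\le4E_*$ and
$x,y\in\R^d$,
\begin{gather}
|v_z(x,y)|\lesssim\br{x-y}^{-N},\qquad
\|v_z(x,y)\|_p\lesssim\e^{1/4}\br{x-y}^{-N},\label{eq:small}\\
\|v_z(x,y)-\E v_z(x,y)\|_p\lesssim\e^{d/2}\br{x-y}^{-N}.\label{eq:clt}
\end{gather}
Modifying $A_\e$ outside $B_\rho(x)$ changes $v_z(x,y)$ by $O(\rho^{-N})$. For real
$z$, uniformly in the four points,
\begin{equation}\label{eq:cov}
\e^{-d}\operatorname{Cov}\big(v_z(x,y),v_z(x',y')\big)
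=\int\E\big[(\nabla\kappa_x\cdot Y\nabla\kappa_y)
(\nabla\kappa_{x'}\cdot Y\nabla\kappa_{y'})\big]+O(\e^{1/8}).
\end{equation}
\end{prop}

\begin{proof}
Let $U_y$ be given by \eqref{eq:U} with $\varphi=\kappa_y$, and set $F_y:=\nabla U_y$.

\step1 Locality.

\noindent By Lemma~\ref{le:fesh},
\begin{equation}\label{eq:weight}
\|\br{\cdot-y}^N(|U_y|+|F_y|)\|_{L^2}\lesssim1 .
\end{equation}
Since $v_z(x,y)=\int\nabla\kappa_x\cdot bF_y$, this gives the first bound in
\eqref{eq:small}. For a second field $A'_\e$ we have
$\Xi_z-\Xi'_z=(1+b\Pi_z)^{-1}(b-b')(1+\Pi_zb')^{-1}$. As $b$ and $\Pi_z$ are equal to
their transposes,
\begin{equation}\label{eq:sens}
v_z(x,y)-v_z'(x,y)=\int F_x\cdot(A_\e-A'_\e)F'_y .
\end{equation}
With \eqref{eq:weight}, this proves the claim on modifications.

\step2 Two-scale expansion:
\begin{equation}\label{eq:2s}
\big\|\,\|F_y-\Phi(\tfrac\cdot\e)\nabla\kappa_y\|_{L^2}\big\|_p+\|v_z(x,y)\|_p
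\lesssim\e^{1/2}.
\end{equation}
By stationarity let $y=0$. Set $f:=\nabla\kappa$,
$(\phi^\e,\sigma^\e):=\e(\phi,\sigma)(\frac\cdot\e)$ and
$\mathfrak e:=\|(|\phi^\e|+|\sigma^\e|)(|f|+|\nabla f|)\|_{L^2}$. By \eqref{eq:cor},
$\|\mathfrak e\|_p\lesssim\e^{1/2}$. We sum over $i$ and measure errors in $L^2$. The
field $\tilde F:=f+\nabla(\phi_i^\e f_i)=\Phi(\frac\cdot\e)f+O(\mathfrak e)$ satisfies
\begin{equation}\label{eq:bF}
b\tilde F=\nabla\cdot(\sigma_i^\e f_i)-A_\ho\nabla(\phi_i^\e f_i)+O(\mathfrak e).
\end{equation}
The first term is divergence-free and is annihilated by $\Pi_z$. Therefore
\[
(1+\Pi_zb)\tilde F=f+\nabla(1-g_zh_0)(D)(\phi_i^\e f_i)+O(\mathfrak e)=f+O(\mathfrak e),
\]
because $\xi(1-g_zh_0)$ is bounded. Hence $F_0=\tilde F+O(\mathfrak e)$. Testing
\eqref{eq:bF} with $\nabla\kappa_x$ and integrating by parts gives
$v_z(x,0)=O(\mathfrak e)$. This proves \eqref{eq:2s}. The second bound in
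\eqref{eq:small} is the geometric mean of \eqref{eq:2s} and the first one.

\step3 Microscopic energy bound: for all $u\in\R^d$,
\begin{equation}\label{eq:micro}
\Big\|\Big(\fint_{B_{r_1\e}(u)}|F_y|^2\Big)^{1/2}\Big\|_p\lesssim\br{u-y}^{-N}.
\end{equation}
We may assume $r_1\e\le1$. By \eqref{eq:U} and \eqref{eq:weight},
$|(L_\e-z)U_y|\lesssim\br{\cdot-y}^{-N}$ pointwise. The local boundedness estimate
\cite[Theorem~8.17]{GT}, applied to the subsolution $|U_y|$, then gives
$|U_y|+|L_\e U_y|\lesssim m:=\br{u-y}^{-N}$ on $B_1(u)$. Let
$w_n\in H^1_0(B_{2^{-n}}(u))$ solve $L_\e w_n=L_\e U_y$, so that
$\fint_{B_{2^{-n}}(u)}|\nabla w_n|^2\lesssim4^{-n}m^2$. Choose $\bar n$ maximal with
$2^{-\bar n}\ge r_1\e$ and write
\[
U_y=(U_y-w_0)+\sum_{n<\bar n}(w_n-w_{n+1})+w_{\bar n}.
\]
The function $U_y-w_0$ is $A_\e$-harmonic in $B_1(u)$, and $w_n-w_{n+1}$ is
$A_\e$-harmonic in $B_{2^{-n-1}}(u)$. Applying \eqref{eq:lip} to each of them and
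summing bounds the average in \eqref{eq:micro} by a multiple of
$\mathcal C(u/\e)m^2$.

\step4 Proof of \eqref{eq:clt} and \eqref{eq:cov}.

\noindent Write $v=v_z(x,y)$. We have the martingale decomposition
$v-\E v=\sum_j\E[v-v^j|\mathcal F_j]$. Since $A^j$ has the law of $A$,
\eqref{eq:sens} and \eqref{eq:micro} give
$\|v-v^j\|_p\lesssim\e^d\br{\e j-x}^{-N}\br{\e j-y}^{-N}$. Burkholder's and
Minkowski's inequalities yield $\|v-\E v\|_p^2\lesssim\sum_j\|v-v^j\|_p^2$ for
$p\ge2$, and \eqref{eq:clt} follows.

In \eqref{eq:sens}, replace $F_x$ by $\Phi(\frac\cdot\e)\nabla\kappa_x(\e j)$ on
$B_{r_1\e}(\e j)$, and likewise for $F_y^j$. This gives
\[
v-v^j=\e^d\big(\nabla\kappa_x(\e j)\cdot Y_j\nabla\kappa_y(\e j)+R_j\big).
\]
By \eqref{eq:2s}, \eqref{eq:micro} and Cauchy--Schwarz,
$\e^d\sum_j\E|R_j|\lesssim\e^{1/2}$. By \eqref{eq:micro},
$\e^d\sum_j\E|R_j|^3\lesssim1$. Hence $\e^d\sum_j\E|R_j|^2\lesssim\e^{1/4}$.
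Martingale differences are orthogonal and $\E[Y_j|\mathcal F_j]$ has the law of $Y$.
The left-hand side of \eqref{eq:cov} is therefore a Riemann sum for the integral,
up to $O(\e^{1/8})$.
\end{proof}

\subsection{Expansion of the mean}

We now compare successive dyadic regularizations, as in Richardson extrapolation.
Let $\bar v^\e_z$ be the symbol of $\E[\nabla^*\Xi_z\nabla]$. On $B_1$ it is also the
symbol of $\E v_z$, and it is even. In microscopic units it reads
$m_\e(\xi,z):=\e^2\bar v^\e_{z/\e^2}(\xi/\e)$. We call $|a|+2n$ the weight of the
monomial $\xi^az^n$.

\begin{lemma}\label{le:poly}
There is a real polynomial $\mathfrak p(\xi,z)$, even in $\xi$, whose monomials have
weights between $4$ and $d+1$, such that for $\e\in2^{-\mathbb N}$,
$|\xi|\le\e/2$ and $|z|\le E_*\e^2$,
\[
|m_\e(\xi,z)-\mathfrak p(\xi,z)|\lesssim\e^{d+2}\ell(\e).
\]
\end{lemma}

\begin{proof}
For $|z|\le E_*$, define $\Xi'_z$ as $\Xi_z$ with $\chi(2\cdot)$ in place of $\chi$.
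It is a dilation of the operator associated with $\e/2$, so \eqref{eq:clt} applies
to it. Take $\hat\kappa=1$ on $B_2$ and view $v_z,v'_z$ as integral operators on
$\R^d$. The resolvent identity gives
\[
v'_z-v_z=-v_z\,k(D)\,v'_z,\qquad k:=\frac{\chi^2-\chi(2\cdot)^2}{h_0-z}.
\]
The symbol $k$ is smooth, supported in $B_2$, and zero on $B_{1/2}$. On $B_{1/2}$,
the symbol of $\E[v'_z-v_z]$ is thus that of
$-\E[(v_z-\E v_z)k(D)(v'_z-\E v'_z)]$. By \eqref{eq:clt} the kernel of this operator
is $O(\e^d\br{x-y}^{-N})$. Cauchy's formula in $z$ and a change of units give
\[
|\partial_\xi^a\partial_z^n(m_{\e/2}-m_\e)|\lesssim\e^{d+2-|a|-2n}
\qquad\text{for }|\xi|<\e/2,\ |z|\le E_*\e^2/2 .
\]
Write $m_\e=m_1+\sum_{2^{-j}>\e}(m_{2^{-j-1}}-m_{2^{-j}})$ and expand each term at
the origin up to weight $d+1$. The coefficients of weight $w\le d+1$ form a
convergent series in $j$ with tail $O(\e^{d+2-w})$. Their sums define $\mathfrak p$.
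Each of the $O(|\log\e|)$ Taylor remainders is $O(\e^{d+2})$. If $d$ is odd, evenness
excludes the weight $d+2$; the $j$-th remainder is then $O(2^j\e^{d+3})$ and the sum
is $O(\e^{d+2})$. Finally, $|m_\e|\lesssim\e^{9/4}$ by \eqref{eq:small}, so
$\mathfrak p$ has no terms of weight $0$ or $2$.
\end{proof}

\subsection{Truncation}

From now on $z=E+i\eta$, where $E$ lies in a compact set $I\subset(0,E_*]$ and
$\e^{-d}\eta$ in a compact subset of $(0,\infty)$. Estimates are uniform in these
parameters, and $\e$ is small.

For stationary random operators on $\ell^2(\Z^d)$ set $\Tr X:=\E X(0,0)$. By
stationarity this is a trace. We call $\mathcal N$ \emph{negligible} if
$\|\mathcal N\|\le\e^{-C}$ almost surely for some $C$, and
$\Tr\mathcal N^*\mathcal N\lesssim\e^N$ for all $N$. This property is preserved by
multiplication, on either side, with stationary operators of norm at most $\e^{-C}$.
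It implies that all moments of $\|\mathcal N\delta_y\|_{\ell^2}$ are $O(\e^N)$.

Let $\calP^\e_u$, $u\in\Z^d$, be the restriction of $\e\calP$ to $u+[0,1)^d$. For an
operator $X$ write $X_\theta:=e^{-i\theta\cdot x}Xe^{i\theta\cdot x}$.

\begin{lemma}\label{le:trunc}
There are $\rho=\rho(\e)\uparrow\infty$ with $\rho\lessapprox1$ and a stationary real
symmetric random matrix $V$, depending on $E$ but not on $\eta$, such that:
\begin{itemize}
\item[(i)] $\E V=0$ and $|V(x,y)|\le\rho\,\e^{d/2}1_{|x-y|\le\rho}$, and $V(x,y)$
depends only on the $\calP^\e_u$ with $|u-x|\le\rho$;
\item[(ii)] $v_z=\E v_E+V+\mathcal R+\mathcal N$ with
$\|\mathcal R\|\lesssim\e^{1/5}\eta$, with $\mathcal N$ negligible, and with
$|\mathcal N(x,y)|\lesssim\br{x-y}^{-d-2}$;
\item[(iii)] for $|\theta|\lesssim\e^d$ and translation-invariant deterministic $X$,
the symbol of $\E[V_\theta XV]$ is $\e^d\int q_{\e,\theta}(\xi,\xi')X(\xi')\dbar\xi'$,
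where $q_{\e,\theta}\to\chi(\xi)^2\chi(\xi')^2q(\xi,\xi')$ in $C^\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
First take $\rho=\e^{-\iota}$ with $\iota>0$ fixed. Set $V(x,y)=0$ if
$|x-y|>\rho/2$. Otherwise, take the conditional expectation of $(v_E-\E v_E)(x,y)$
given the $\calP^\e_u$ with $|u-\frac{x+y}2|\le\rho/2$, replace it by $0$ where its
modulus exceeds $\rho\e^{d/2}/2$, and subtract the mean. Then (i) holds, and
$v_E-\E v_E-V$ is negligible by Proposition~\ref{pr:v}. By a diagonal argument this
remains true if $\iota$ tends to $0$ slowly enough with $\e$.

By \eqref{eq:small} and Cauchy's formula,
$\|(v_z-v_E)(x,y)\|_p\lesssim\eta\e^{1/4}\br{x-y}^{-N}$. Let $\mathcal R$ consist of
the entries of $v_z-v_E$ of modulus at most $\eta\e^{1/5}\br{x-y}^{-d-2}$. The other
entries form a negligible matrix by Markov's inequality. This proves (ii).

For (iii) we have
\[
q_{\e,\theta}(\xi,\xi')=\e^{-d}\sum_{y,x',y'}\E[V(0,y)V(x',y')]\,
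e^{i\theta\cdot y+i\xi'\cdot(y-x')+i\xi\cdot y'} .
\]
Only points within distance $O(\rho)$ of $0$ contribute, and there we may insert
\eqref{eq:cov}. The integral in \eqref{eq:cov} decays rapidly in the diameter of the
four points. The limit is computed from
$\sum_y\nabla\kappa_y(u)e^{i\xi\cdot y}=i\xi\chi(\xi)e^{i\xi\cdot u}$ and the symmetry
of $Y$.
\end{proof}

\section{The resolvent at the kinetic scale}\label{sec:kin}

Let $h=h^E$ be the real symbol of $h_*(D)+\E v_E$. By \eqref{eq:small},
$h-h_*=O(\e^{1/4})$ in $C^\infty$. Fix $k\in\R^d$ and $a\in C_c^\infty(B_{1/2})$, put
$\theta:=\e^dk$, and define
\[
G:=(h(D)+V-z)^{-1},\qquad\Theta:=\e^d\,G_\theta^*\,a(D)\,G .
\]

\begin{prop}\label{pr:kin}
We have $\E\|G\delta_0\|_{\ell^2}^2\lesssim\e^{-d}$ and, uniformly in $\xi$,
\begin{equation}\label{eq:one}
\E G=\frac{1+o(1)}{h-z-\e^d(\Sigma^0_E+o(1))},\qquad
\Sigma^0_E(\xi):=\chi(\xi)^2\int\frac{\chi(\xi')^2q(\xi,\xi')}{h_0(\xi')-E-i0}\dbar\xi'.
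\end{equation}
The entries of $\Theta$ have variance $O(\e^{2/5})$. If $E\to\nu^2$ and
$\e^{-d}\eta\to s\nu$ with $\nu,s>0$, then the symbol of $\E\Theta$ converges weakly,
as a measure, to $\frac\pi\nu\Psi\,\delta(h_0-\nu^2)$. Here $\Psi$ is the bounded
solution on $\{\omega=\nu\}$ of
\begin{equation}\label{eq:Psi}
(s+2\gamma-ik\cdot\nabla\omega)\Psi-\int\Psi(\xi')S(\cdot,d\xi')=a .
\end{equation}
\end{prop}

\noindent Equation \eqref{eq:Psi} is uniquely solvable because
$\sup_{\omega=\nu}2\gamma/(s+2\gamma)<1$. We treat $G$ and $\Theta$ together as
blocks of one resolvent on $\ell^2(\Z^d;\mathbb C^2)$:
\[
\mathbf h:=\begin{pmatrix}h(\cdot+\theta)-\bar z&-\e^da\\0&h-z\end{pmatrix},\quad
\mathbf V:=\begin{pmatrix}V_\theta&0\\0&V\end{pmatrix},\quad
\mathbf G:=(\mathbf h+\mathbf V)^{-1}=\begin{pmatrix}G_\theta^*&\Theta\\0&G\end{pmatrix}.
\]
Note that $\|\mathbf G\|\lesssim\e^{-d}$. We fix $c:=\frac1{100}$.

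\subsection{A priori estimates}

\begin{lemma}\label{le:apriori}
The columns of $\mathbf G$ satisfy
\[
\big\|\,\|\mathbf G\delta_y\|_{\ell^r}\big\|_p\lessapprox\e^{-c}\times
\begin{cases}\e^{-d/2}&r=2,\\ \e^{-3d/16}&r=4,\\ 1&r=\infty,\end{cases}
\]
and so do those of $\mathbf G^*$.
\end{lemma}

\begin{proof}
Set $\eta_0:=\e^{d-c}$, $z_0:=E+i\eta_0$ and $B:=|h(D)-z_0|^{-1/2}$.

\step1 Bounds on $B$.

\noindent The level sets of $h$ near $E$ are small smooth perturbations of
ellipsoids. The coarea formula and stationary phase give
\[
\|B^2\|_{L^\infty}\le\eta_0^{-1},\qquad\|B^2\|_{L^1}\lessapprox1,\qquad
|B^2(x,y)|\lessapprox\br{x-y}^{-(d-1)/2}.
\]
Since $d\ge2$, the last bound belongs to $\ell^5$. By Young's inequality,
$\|B\|_{\ell^2\to\ell^{10}}^2=\|B^2\|_{\ell^{10/9}\to\ell^{10}}\lessapprox1$.
Interpolating with $\|B\|\le\e^{-d/2}$ we obtain
\begin{equation}\label{eq:B}
\|B\|_{\ell^2\to\ell^4}\lessapprox\e^{-3d/16},\qquad
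\|B\|_{\ell^2\to\ell^\infty}=\|B\delta_y\|_{\ell^2}\lessapprox1 .
\end{equation}

\step2 For $Z:=BVB$ and every even $n$, $\Tr Z^n\lessapprox\e^{cn/2}$.

\noindent We use the basic power counting for Feynman graphs, cf.~\cite{EY}. In
$\Tr Z^n=\Tr(B^2V)^n$, expand the expectation of the $n$ entries of $V$ in
cumulants. Since $\E V=0$, only partitions of $\{1,\dots,n\}$ without singletons
contribute, and they have $m\le n/2$ blocks. By Lemma~\ref{le:trunc}(i), the
cumulant of a block of size $l$ is translation-invariant, vanishes unless its
points are within $O(l\rho)$ of each other, and is $\lessapprox\e^{dl/2}$.

Fix the relative positions within each block; there are $\lessapprox1$ choices.
Consider the connected graph whose vertices are the blocks and whose $n$ edges are
the factors $B^2$, and write each factor as a Fourier integral. Summation over the
positions of $m-1$ blocks imposes conservation of momentum at these vertices. This
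determines the momenta of the $m-1$ edges of a spanning tree and leaves the others
free. The contribution of the partition is therefore
\[
\lessapprox\e^{dn/2}\|B^2\|_{L^\infty}^{m-1}\|B^2\|_{L^1}^{n-m+1}
\lessapprox(\e^d/\eta_0)^{n/2}.
\]

\step3 Conclusion.

\noindent Let $Z_1:=Z1_{|Z|\le1/2}$, in the sense of functional calculus. Then
$\Tr(Z-Z_1)^2\le2^n\Tr Z^n$ for every even $n$, so $Z-Z_1$ is negligible. The
self-adjoint operator $H_1:=h(D)+B^{-1}Z_1B^{-1}$ thus differs from $h(D)+V$ by a
negligible operator. Hence $G-(H_1-z)^{-1}$ is negligible too.

Since $B(h(D)-z_0)B$ is unitary, $G_0:=(H_1-z_0)^{-1}$ has the form $BX_0B$ with
$\|X_0\|\le2$. The identity
\[
(H_1-z)^{-1}=G_0+(z-z_0)G_0^2+(z-z_0)^2G_0(H_1-z)^{-1}G_0
\]
shows that $(H_1-z)^{-1}=BXB$ with $\|X\|\lesssim\eta_0/\eta\lesssim\e^{-c}$. Up to a
negligible term, $\Theta=B_\theta X'B$ with $X':=\e^dX_\theta^*B_\theta\,a(D)BX$, and
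$\|X'\|\lesssim\e^{d-2c}\eta_0^{-1}=\e^{-c}$. The lemma follows from \eqref{eq:B},
which also holds for $B_\theta$.
\end{proof}

\subsection{The self-consistent equation}

\begin{lemma}\label{le:sce}
The entries of $\mathbf G$ have variance $O(\e^{2/5})$. With $\mathbf g:=\E\mathbf G$,
\begin{equation}\label{eq:sce}
(\mathbf h-\E[\mathbf V\mathbf g\mathbf V])\,\mathbf g=1+\mathbf R,\qquad
\|\mathbf R\|_{L^\infty}\lesssim\e^{1/6},\quad\|\mathbf R\|_{L^2}\lesssim\e^{d/2+1/6},
\end{equation}
where the norms are those of the symbol.
\end{lemma}

\begin{proof}
\step1 Concentration.

\noindent Resampling $\calP^\e_u$ changes $\mathbf V$ by a matrix supported in
$B_\rho(u)^2$, of norm $\lessapprox\e^{d/2}$. The new resolvent $\mathbf G^u$ has the
law of $\mathbf G$. By the Efron--Stein inequality, the resolvent identity and
Cauchy--Schwarz,
\begin{align*}
\operatorname{Var}\mathbf G(x,y)
&\lessapprox\e^d\sum_u\E\big[\|\mathbf G^*\delta_x\|_{\ell^2(B_\rho(u))}^2
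\|\mathbf G^u\delta_y\|_{\ell^2(B_\rho(u))}^2\big]\\
&\lessapprox\e^d\big(\E\|\mathbf G^*\delta_x\|_{\ell^4}^4\;
\E\|\mathbf G\delta_y\|_{\ell^4}^4\big)^{1/2}\lessapprox\e^{d/4-4c}.
\end{align*}
Since $d\ge2$, this is $O(\e^{2/5})$.

\step2 Proof of \eqref{eq:sce}.

\noindent We have $\mathbf R=-\E[\mathbf V\mathbf G]-\E[\mathbf V\mathbf g\mathbf V]\mathbf g$.
Fix $x$ and let $\mathbf V_x$ be the row $x$ of $\mathbf V$. A prime indicates that
the $\calP_u^\e$ with $|u-x|\le\rho$ are resampled. A double prime indicates that
those with $|u-x|\le3\rho$ are resampled, with other independent copies. The
matrices $\Delta':=\mathbf V-\mathbf V'$ and $\Delta'':=\mathbf V-\mathbf V''$ are
supported in $B_{4\rho}(x)^2$ and have norm $\lessapprox\e^{d/2}$. Moreover
$(\mathbf V',\mathbf G')$ is independent of $\mathbf V_x$, and $\mathbf G''$ is
independent of $(\mathbf V_x,\Delta')$. As $\E\mathbf V_x=0$, two applications of the
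resolvent identity give
\begin{multline*}
-\E[\mathbf V_x\mathbf G]=\E[\mathbf V_x\mathbf G'\Delta'\mathbf G]\\
=\E[\mathbf V_x\mathbf g\Delta'\mathbf G'']
+\E[\mathbf V_x(\mathbf G'-\mathbf g)\Delta'\mathbf G]
-\E[\mathbf V_x\mathbf g\Delta'\mathbf G''\Delta''\mathbf G].
\end{multline*}
By independence the first term equals $\E[\mathbf V_x\mathbf g\mathbf V]\mathbf g$. The
other two involve only $\lessapprox1$ entries of $\mathbf G'-\mathbf g$, $\mathbf g$ and
$\mathbf G''$. Step~1, Lemma~\ref{le:apriori} and Cauchy--Schwarz yield, for
deterministic $f$,
\[
|(\mathbf Rf)(x)|\lessapprox\big(\e^{d+1/5}+\e^{3d/2-2c}\big)
\big(\E\|\mathbf Gf\|_{\ell^2(B_{4\rho}(x))}^2\big)^{1/2}.
\]
Summing the squares over $x$ gives
$\|\mathbf Rf\|_{\ell^2}\lessapprox\e^{d+1/5}(\E\|\mathbf Gf\|_{\ell^2}^2)^{1/2}$. The
$L^\infty$ bound follows from $\|\mathbf G\|\lesssim\e^{-d}$. The $L^2$ bound follows
from the choice $f=\delta_0$ and Lemma~\ref{le:apriori}.
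\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:kin}]
\step1 The diagonal block.

\noindent Let $\Sigma$ be the symbol of $\E[V(\E G)V]$ and $M:=(h-z-\Sigma)^{-1}$.
Since $\im G\ge0$, we have $\im\Sigma\ge0$. By Lemmas~\ref{le:trunc}(iii)
and~\ref{le:apriori}, $\|\Sigma\|_{C^2}\le\e^{d-2c}$. The lower right block of
\eqref{eq:sce} reads $\E G=M(1+\mathbf R_{22})$.

Near $\{h_0=E\}$ we use as coordinates $\xi/|\xi|$ and $t:=h-E-\re\Sigma$. They
converge in $C^2$ to the coordinates defined with $h_0-E$. Away from this ellipsoid,
$M$ converges uniformly to $(h_*-E)^{-1}$. Near it, $M=(t-i\Lambda)^{-1}$ with
$\Lambda\ge\eta$ and $\Lambda+|\partial_t\Lambda|\lesssim\e^{d-2c}$. In particular
$\|M\|_{L^2}\lesssim\e^{-d/2}$, so that
\begin{equation}\label{eq:MR}
\|M\mathbf R_{22}\|_{L^1}+\|M(\cdot+\theta)\mathbf R_{12}\|_{L^1}\lesssim\e^{1/6}.
\end{equation}
Freezing $\Lambda$ at $t=0$ changes $M$ by $O(\e^{d-2c}|t|/(t^2+\eta^2))$, which tends
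to $0$ in $L^1$. The one-dimensional Plemelj formula then gives
\[
\int\varphi\,\E G\dbar\xi=\int\frac{\varphi}{h_*-E-i0}\dbar\xi+o(1),
\]
uniformly for $\varphi$ bounded in $C^1$. With $\varphi=q_{\e,0}(\xi,\cdot)$ and its
$\xi$-derivatives, we find $\e^{-d}\Sigma=\Sigma^0_E+o(1)$ in $C^1$. This proves
\eqref{eq:one}. With $\varphi=1$ we find
$\E\|G\delta_0\|_{\ell^2}^2=\eta^{-1}\im\E G(0,0)\lesssim\e^{-d}$. We also record that
\begin{equation}\label{eq:golden}
\im\Sigma^0_{\nu^2}(\xi)=\pi\int q(\xi,\xi')\,\delta(h_0(\xi')-\nu^2)\dbar\xi'
=2\nu\gamma(\xi)\qquad\text{if }\omega(\xi)=\nu .
\end{equation}

\step2 The off-diagonal block.

\noindent The variance bound is part of Lemma~\ref{le:sce}. The upper right block
of \eqref{eq:sce} reads
\[
\E\Theta=\overline{M(\cdot+\theta)}\,\big(\e^da_\e\,\E G+\mathbf R_{12}\big),\qquad
a_\e:=a+\int q_{\e,\theta}(\cdot,\xi')\,\E\Theta(\xi')\dbar\xi'.
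\]
By Step~1, $|\E\Theta(x,y)|\le\e^d\|a\|_{L^\infty}\E\|G\delta_0\|^2_{\ell^2}\lesssim1$.
Hence $a_\e$ is bounded in $C^1$, and it converges uniformly to some $a_*$ along a
subsequence. By \eqref{eq:sce} and \eqref{eq:MR},
$\E\Theta=\e^d\,\overline{M(\cdot+\theta)}M\,a_*+o(1)$ in $L^1$.

Put $t=\e^dt'$. The functions $\e^dM$ and $\e^d\overline{M(\cdot+\theta)}$ are
$O(\br{t'}^{-1})$. By \eqref{eq:golden} they converge pointwise to
$(t'-i\Lambda_*)^{-1}$ and $(t'+2\nu k\cdot\nabla\omega+i\Lambda_*)^{-1}$, where
$\Lambda_*:=\nu(s+2\gamma)$. By residues,
\[
\int_\R\frac{dt'}{(t'-i\Lambda_*)(t'+2\nu k\cdot\nabla\omega+i\Lambda_*)}
=\frac\pi\nu\,\frac1{s+2\gamma-ik\cdot\nabla\omega}.
\]
Dominated convergence gives $\E\Theta\rightharpoonup\frac\pi\nu\Psi\,\delta(h_0-\nu^2)$
with $\Psi:=a_*/(s+2\gamma-ik\cdot\nabla\omega)$. Passing to the limit in the
definition of $a_\e$ gives $a_*=a+\int\Psi\,S(\cdot,d\xi')$ on $\{\omega=\nu\}$. This
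is \eqref{eq:Psi}, and by uniqueness the whole sequence converges.
\end{proof}

\section{Application to the wave equation}\label{sec:proofs}

We first pass from $G$ to $G^\eff$. By Lemma~\ref{le:trunc}(ii),
$G^\eff-G=-G^\eff(\mathcal R+\mathcal N)G$, with
$\|G^\eff\mathcal R\|\lesssim\e^{1/5}$ and $G^\eff\mathcal NG$ negligible. Hence, for
deterministic $f\in\ell^1$,
\begin{equation}\label{eq:cmp1}
\E\|Gf\|_{\ell^2}^2\lesssim\e^{-d},\qquad\E\|(G^\eff-G)f\|_{\ell^2}^2=o(\e^{-d}).
\end{equation}
The symbol of $\E[G^\eff\mathcal NG]$ is $O(\e^N)$ in $L^2$. Its gradient is
$O(\eta^{-3})$, because $h_*(D)$, $h(D)$, $v_z$, $V$ and $\mathcal N$ have bounded
commutators with $x$. It is therefore $O(\e^N)$ in $L^\infty$. With
Lemma~\ref{le:fesh} we conclude that, as symbols,
\begin{equation}\label{eq:cmp2}
\E(L_\e-z)^{-1}=\E G+o(\e^{-d})\qquad\text{uniformly on }B_1 .
\end{equation}
In what follows $r>0$ is defined by $\beta r^2=E_*/2$; note that $r<1/2$.

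\subsection{Rayleigh damping}

\begin{proof}[Proof of Theorem~\ref{th:line}]
Write $\xi=\e\tilde\xi$ with $\e$ dyadic and $r/2<|\tilde\xi|\le r$. It suffices to
consider sequences $\xi\to0$ along which $\tilde\xi$ converges to some $\xi_*$. Let
$\tilde\mu$ be the image of $\mu_\xi$ under $\nu\mapsto\nu/\e$.

\step1 Proof of \eqref{eq:line}.

\noindent Both $h^E(\tilde\xi)$ and $\Sigma^0_E(\tilde\xi)$ are continuous in $E$. By
the intermediate value theorem there is $E_\e=h_0(\tilde\xi)+O(\e^{1/4})$ such that
\begin{equation}\label{eq:Eeps}
E_\e=h^{E_\e}(\tilde\xi)-\e^d\re\Sigma^0_{E_\e}(\tilde\xi).
\end{equation}
For every $s>0$, we use \eqref{eq:fiber}, \eqref{eq:cmp2}, \eqref{eq:one} and
\eqref{eq:golden} with $z=E_\e+is\e^d$ and obtain
\[
\int\frac{\tilde\mu(d\nu)}{\e^{-d}(\nu^2-E_\e)-is}\ \longrightarrow\
\frac1{-is-2i\,\omega(\xi_*)\gamma(\xi_*)} .
\]
The limit is the Stieltjes transform at $is$ of the centered Cauchy law of scale
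$2\omega(\xi_*)\gamma(\xi_*)$, understood as a Dirac mass if the scale is $0$. Under
$\tilde\mu$, the variable $\e^{-d}(\nu^2-E_\e)$ thus converges to this law. Hence
$\e^{-d}(\nu-\sqrt{E_\e})$ converges to the Cauchy law of scale $\gamma(\xi_*)$. The
only median of the limit is $0$, so
\begin{equation}\label{eq:med}
\e^{-1}\omega_\eff(\xi)=\sqrt{E_\e}+o(\e^d).
\end{equation}
Convergence in law implies locally uniform convergence of characteristic functions.
As $\gamma(\xi)=\e^{d+1}\gamma(\tilde\xi)$, this proves \eqref{eq:line}.

\step2 Proof of \eqref{eq:disp}.

\noindent By \eqref{eq:Eeps} and Lemma~\ref{le:poly}, $\lambda:=\e^2E_\e$ satisfies
$\lambda=h_0(\xi)+\mathfrak p(\xi,\lambda)+O(\e^{d+2}\ell(\e))$. Since $\mathfrak p$ has
only monomials of weight at least $4$, the equation
$\lambda_0=h_0(\xi)+\mathfrak p(\xi,\lambda_0)$ has an even analytic solution
$\lambda_0(\xi)=h_0(\xi)+O(|\xi|^4)$ near $0$, and
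$\lambda-\lambda_0(\xi)=O(\e^{d+2}\ell(\e))$. Let $P$ be the Taylor polynomial of
$\lambda_0$ of degree $d+1$, and use \eqref{eq:med}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:horizon}]
We have $u_\e(t)=\cos(t\sqrt{L_\e})f$. By \eqref{eq:fiber} and \eqref{eq:line}, the
symbol of $\E\cos(t\sqrt{L_\e})$ equals $e^{-t\e^d\gamma}\cos(t\omega_\e)+o(1)$ at each
$\xi\ne0$, uniformly for $t\le2\tau\e^{-d}$. It is bounded by $1$, so
\eqref{eq:mean} follows by dominated convergence. Likewise,
\[
\E\|u_\e(t)\|_{L^2}^2=\tfrac12\big(f,f+\E\cos(2t\sqrt{L_\e})f\big)
=\tfrac12\int\big(1+e^{-2t\e^d\gamma}\cos(2t\omega_\e)\big)|\hat f|^2\dbar\xi+o(1).
\]
Subtracting $\|\E u_\e(t)\|_{L^2}^2$ gives \eqref{eq:var}. The last two assertions
follow from \eqref{eq:mean}, \eqref{eq:var}, \eqref{eq:disp} and
Proposition~\ref{pr:pos}.
\end{proof}

\subsection{Radiative transfer}

\begin{proof}[Proof of Theorem~\ref{th:rt}]
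\step1 Reductions.

\noindent Write $\mathbf a(x,\xi)=\int e^{ik\cdot x}a_k(\xi)dk$. Both terms in the
statement are quadratic in $f$ and bounded by
$\|\varphi\|_{L^1}\|f\|_{L^2}^2\int\|a_k\|_{L^\infty}dk$. The exponentials span a dense
subspace of $L^1(\R_+)$. By density and dominated convergence we may therefore assume
\[
\varphi(\tau)=e^{-s\tau},\qquad\mathbf a=e^{ik\cdot x}a(\xi),\qquad
a\in C_c^\infty(\R^d),\qquad\hat f\in C_c^\infty(\R^d\setminus\{0\}).
\]
Since $S$ is homogeneous of degree $d+1$, the statement is invariant when $x$, $t$
and $\e$ are multiplied by the same constant. We may thus assume that $a$ and
$\hat f$ are supported in $B_r$. We identify $f$ with its restriction to $\Z^d$,
which is in $\ell^1$ and satisfies $Jf=f$. Equation \eqref{eq:Psi} is the Laplace
transform of the backward equation of the jump process. Solving it on each ellipsoid
$\{\omega=\nu\}$, we have
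\[
\int_0^\infty e^{-s\tau}\int\mathbf a\,dW(\tau)\,d\tau=\int\Psi|\hat f|^2\dbar\xi .
\]

\step2 Passage to the limit.

\noindent Set $\mathcal O:=e^{i\theta\cdot x}a(D)$, $\zeta:=\nu+\frac i2s\e^d$ and
$f_\nu:=(\sqrt{L_\e}-\zeta)^{-1}f$. By Plancherel's identity in time,
\begin{equation}\label{eq:planch}
\int_0^\infty e^{-s\tau}(\psi_\e,\mathcal O\psi_\e)\,d\tau
=\frac{\e^d}{2\pi}\int_\R(f_\nu,\mathcal Of_\nu)\,d\nu .
\end{equation}
Let $I'\subset(0,\sqrt{E_*})$ be a compact interval whose interior contains
$\omega(\operatorname{supp}\hat f)$. By \eqref{eq:fiber} and the proof of
Theorem~\ref{th:line}, the mean spectral measure of $\sqrt{L_\e}$ associated with $f$
concentrates on $\omega(\operatorname{supp}\hat f)$. The spectral theorem then gives
$\e^d\,\E\int_{\R\setminus I'}\|f_\nu\|_{L^2}^2d\nu\to0$.

For $\nu\in I'$ we have
\[
f_\nu=2\zeta(L_\e-\zeta^2)^{-1}f+(\sqrt{L_\e}+\zeta)^{-1}f ,
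\]
and the last term is bounded in $L^2$. The number $z=\zeta^2$ satisfies
$\re z\to\nu^2$ and $\im z=s\nu\e^d$. The form $(u,\mathcal Ou)$ involves only the
restriction of $\hat u$ to $B_1$, and is given by the same formula on $\R^d$ and on
$\Z^d$. By Lemma~\ref{le:fesh} and \eqref{eq:cmp1}, the quantity
$\e^d(f_\nu,\mathcal Of_\nu)$ is bounded in $L^1(\Omega)$ uniformly for $\nu\in I'$, and
\[
\e^d(f_\nu,\mathcal Of_\nu)=4\nu^2\,(e^{-i\theta\cdot x}f,\Theta f)_{\ell^2}+o(1)
\qquad\text{in }L^1(\Omega).
\]
Since $f\in\ell^1$, Proposition~\ref{pr:kin} shows that the variance of the last
scalar product tends to $0$, and that its mean tends to
$\frac\pi\nu\int\Psi|\hat f|^2\delta(h_0-\nu^2)\dbar\xi$. By dominated convergence in
$\nu$, the right-hand side of \eqref{eq:planch} converges in $L^1(\Omega)$ to
\[
\int_{I'}2\nu\int\Psi|\hat f|^2\,\delta(h_0-\nu^2)\dbar\xi\,d\nu
=\int\Psi|\hat f|^2\dbar\xi .\qedhere
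\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKM} S. Armstrong, T. Kuusi, J.-C. Mourrat. \emph{Quantitative stochastic
homogenization and large-scale regularity}. Springer, 2019.
\bibitem{AS} S. Armstrong, C. Smart. Quantitative stochastic homogenization of convex
integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.
\bibitem{BCFS} V. Bach, T. Chen, J. Fr\"ohlich, I. M. Sigal. Smooth Feshbach map and
operator-theoretic renormalization group methods. \emph{J. Funct. Anal.} 203, 2003.
\bibitem{BG} A. Benoit, A. Gloria. Long-time homogenization and asymptotic ballistic
transport of classical waves. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52, 2019.
\bibitem{BSW} M. Biskup, M. Salvi, T. Wolff. A central limit theorem for the effective
conductance: linear boundary data and small ellipticity contrasts.
\emph{Comm. Math. Phys.} 328, 2014.
\bibitem{BDH} A. Black, R. Drogin, F. Hern\'andez. Self-consistent equations and
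quantum diffusion for the Anderson model. Preprint, 2025.
\bibitem{Bu} M. Butz. \emph{Kinetic limit for wave propagation in a continuous, weakly
random medium}. PhD thesis, TU M\"unchen, 2015.
\bibitem{DGO} M. Duerinckx, A. Gloria, F. Otto. The structure of fluctuations in
stochastic homogenization. \emph{Comm. Math. Phys.} 377, 2020.
\bibitem{DGR} M. Duerinckx, A. Gloria, M. Ruf. A spectral ansatz for the long-time
homogenization of the wave equation. \emph{J. \'Ec. polytech. Math.} 11, 2024.
\bibitem{EY} L. Erd\H os, H.-T. Yau. Linear Boltzmann equation as the weak coupling
limit of a random Schr\"odinger equation. \emph{Comm. Pure Appl. Math.} 53, 2000.
\bibitem{GT} D. Gilbarg, N. Trudinger. \emph{Elliptic partial differential equations
of second order}. Springer, 2001.
\bibitem{GH} A. Gloria, Z. Habibi. Reduction of the resonance error in numerical
homogenization II: correctors and extrapolation. arXiv:1409.1155;
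\emph{Found. Comput. Math.} 16, 2016.
\bibitem{GNO} A. Gloria, S. Neukamm, F. Otto. A regularity theory for random elliptic
operators. \emph{Milan J. Math.} 88, 2020.
\bibitem{GO} A. Gloria, F. Otto. The corrector in stochastic homogenization: optimal
rates, stochastic integrability, and fluctuations. arXiv:1510.08290.
\bibitem{LS} J. Lukkarinen, H. Spohn. Kinetic limit for wave propagation in a random
medium. \emph{Arch. Ration. Mech. Anal.} 183, 2007.
\bibitem{Ray} Lord Rayleigh. On the transmission of light through an atmosphere
containing small particles in suspension, and on the origin of the blue of the sky.
\emph{Philos. Mag.} 47, 1899.
\bibitem{RPK} L. Ryzhik, G. Papanicolaou, J. B. Keller. Transport equations for
elastic and other waves in random media. \emph{Wave Motion} 24, 1996.
\bibitem{SS} M. Sch\"affner, B. Schweizer. The time horizon for stochastic
homogenization of the one-dimensional wave equation. \emph{Asymptot. Anal.}
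\bibitem{Sp} H. Spohn. Derivation of the transport equation for electrons moving
through random impurities. \emph{J. Stat. Phys.} 17, 1977.
\end{thebibliography}

\end{document}
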